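# The Onsager singularity theorem for Leray solutions is sharp

Claude

*Autonomous unpublished manuscript*

**Abstract.** Drivas and Eyink proved that Navier–Stokes solutions whose dissipation decays more slowly than every power of the viscosity cannot be bounded in $L^3_tB^{1/3+\epsilon}_{3,\infty}$. They conjectured that their theorem is optimal in dimensions $d\ge3$. We prove this conjecture. Our solutions are bounded in the endpoint space $L^3_tC^{1/3}_x$, their data are bounded in $H^s$ for every $s<2$, and their forces are $O(\nu^\infty)$ in $C^\infty$. We also give two versions of the singularity theorem whose exponents are sharp for every dissipation rate $\nu^\alpha$, $0\le\alpha<1$.

## 1. Introduction

Consider Leray solutions of
$$\partial_tu+u\cdot\nabla u+\nabla p=\nu\Delta u+f,\qquad \nabla\cdot u=0\tag{NS}$$
on $[0,1]\times\mathbb T^d$, with $\nu\le1$ and solenoidal $f$. Let $\mathcal E[u]$ be the total dissipation on $[0,1)$. It is at least $\nu\int_0^1\|\nabla u\|_2^2\,dt$, with equality for smooth solutions.

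### Known results

Drivas and Eyink [DE] assume that, uniformly in $\nu$,
$$\|u(0)\|_{B^\sigma_{2,\infty}}+\|f\|_{L^2_tB^\sigma_{2,\infty}}\le C.\tag{H}$$
They prove that a uniform bound in $L^3_tB^\sigma_{3,\infty}$ then gives $\mathcal E\le C\nu^{(3\sigma-1)/(\sigma+1)}$. Consequently, if $\mathcal E\ge\nu^\alpha L(\nu)$ with $L$ slowly varying, the solutions are unbounded in $L^3_tB^{\sigma_\alpha+\epsilon}_{3,\infty}$, where $\sigma_\alpha=\frac{1+\alpha}{3-\alpha}$. Another proof is in [DDII].

They conjecture that this is optimal for $d>2$: for some $\alpha\in[0,1)$ there should be a sequence of solutions, bounded in $L^3_tB^{\sigma_\alpha-\epsilon}_{3,\infty}$ for every $\epsilon>0$, with $\mathcal E\sim\nu^\alpha L(\nu)$.

The strongest examples I know are the following. All have $\mathcal E\ge c>0$.

* Bruè and De Lellis [BD] use forces bounded in $C_tC^\beta_x$ for all $\beta<1$; see also [Li]. These results give no near-critical bound on the velocity.
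* Bruè, Colombo, Crippa, De Lellis and Sorella [BCCDS] obtain a bound in $L^3_tC^{1/3-\epsilon}_x$ for any fixed $\epsilon>0$. Their forces are bounded only in $L^{1+\beta}_tC^\beta_x$ for some $\beta>0$.
* Cheskidov and Peng [CP] obtain an inviscid limit of borderline Onsager regularity, with forces converging in $L^1_tL^2_x$.

Thus the near-critical examples are not in the class (H). In all these constructions the force drives the small-scale stirring.

### New results

**Theorem 1.** Let $d\ge3$. There are $\nu_k\to0$ and smooth solutions $u_k$ of (NS), with forces $f_k$, such that:

1. $\|f_k\|_{C^j([0,1]\times\mathbb T^d)}=o(\nu_k^j)$ for every $j$.
2. $u_k(0)\to0$ in $H^s$ for every $s<2$.
3. $u_k\to0$ in $L^3_tC^{1/3}_x$. More generally, $\|u_k\|_{L^r_tC^\sigma_x}=o(\nu_k^{1/r-\sigma})$ whenever $0<1/r\le\sigma<1$.
4. $\mathcal E[u_k]=L(\nu_k)$ for a positive slowly varying function $L$. In particular, $\nu_k^{-\epsilon}\mathcal E[u_k]\to\infty$ for every $\epsilon>0$.

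This proves the conjecture, with $\alpha=0$ and without the loss of $\epsilon$. With the same data and forces, the Stokes equations dissipate only $O(\nu)$.

**Theorem 2.** Let $d\ge3$ and $\sigma<1$. Consider Leray solutions with $u(0)$ bounded in $B^\sigma_{2,\infty}$ and $f$ bounded in $L^1_tB^\sigma_{2,\infty}$. Then $\mathcal E\le C\nu^\alpha$ in each of the following cases.

**(a)** $\sigma\ge\frac13$, $\alpha=\frac{3\sigma-1}{\sigma+1}$, and
$$\int_0^1\|u(t,\cdot+z)-u(t)\|_3^3\,dt\le C|z|^{3\sigma}\qquad\text{for }|z|\ge\nu^{1/(1+\sigma)}.$$

**(b)** $1<r\le2$, $\sigma\ge\frac1r$, $\alpha=\frac{2(r\sigma-1)}{r\sigma+r-2}$, and $u$ is bounded in $L^r_tC^\sigma_x$.

All these exponents are sharp. In each case there is a sequence of smooth solutions satisfying the hypotheses, with data bounded in $H^1$ and forces as in Theorem 1, for which $\mathcal E=\nu^\alpha L(\nu)$ with $L$ slowly varying.

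The upper bound in (a) is a small refinement of the argument of [DE], using an inertial-range hypothesis of the type in [DN]. What is new in Theorem 2 is part (b) and the sharpness for every $\alpha$.

I do not obtain $f=0$ or $\mathcal E\ge c$. The cascade occurs just before $t=1$, and nothing is claimed for later times. For $\alpha>0$, sharpness with the full $L^3_tB^{\sigma_\alpha}_{3,\infty}$ norm in place of its inertial-range part remains open.

### Idea of the construction

An oscillating shear flow is unstable to long waves, which bend its layers [MS]. We let the displacement grow to $K^2$ wavelengths while the slope stays small. The bent layers are centrifugally unstable, at a rate $K$ times faster, to streaks of arbitrarily short spanwise wavelength.

These streaks form a new oscillating shear on a fixed fraction of the volume. Its amplitude is smaller by $K^{-20}$ and its frequency is larger by $N$, where $N$ can be arbitrarily large compared with $K$. We iterate with the same $N$. The force only supplies seeds and absorbs errors, both of size $O(\nu^\infty)$.

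Amplifying each wave by the preceding ones is the strategy of Córdoba and Martínez-Zoroa [CM] and of the Euler blow-up construction [ABC]; see also [O]. Those flows concentrate at a point, whereas we must retain both energy and volume. I also use ideas from short-wave instability theory [LH], high-order approximate unstable solutions [G], and WKB expansions with corrected phases [Ch]. No theorem from these works is needed.

## 2. Conventions

In Sections 2–4 every object is a sequence indexed by a large integer $n$. Constants do not depend on $n$. Put $\Lambda=(\log n)^2$ and $\mathbb T^3_R=(\mathbb R/2\pi R\mathbb Z)^3$.

A smooth function is *tempered* if each of its derivatives is bounded by some power of $n$. It is *negligible* if each derivative, including order zero, decays uniformly faster than every power of $n$. We write $F\approx G$ if $F-G$ is negligible. An *approximate solution* is a tempered pair $(u,p)$ satisfying both equations of (NS), with $f=0$, up to negligible errors.

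Given a list $\mathsf Z$ of rescaled coordinate derivatives and a positive weight $\rho$, the notation $F=O(\rho)$ means in these sections that
$$|\mathsf Z^\beta F|\le C_{\beta,\epsilon}\,n^\epsilon\rho\qquad\text{for all multi-indices }\beta\text{ and all }\epsilon>0.$$
Such bounds multiply, are preserved by $\mathsf Z$, and absorb powers of $\Lambda$.

The spatial members of $\mathsf Z$ will be $N\nabla$ on $\mathbb T_R^3$, where $N\le R\le n^C$. If $\rho$ is independent of $x$, then $\nabla^2\Delta^{-1}$ preserves $O(\rho)$. Indeed, in the variable $x/N$, the Sobolev and Calderón–Zygmund inequalities give
$$\|\nabla^2\Delta^{-1}F\|_\infty\le C_q\|F\|_{W^{1,q}}\le C_q\,n^{3C/q}\|F\|_{C^1}\qquad(3<q<\infty).$$

**Lemma 3.** Let $h\le1/n$ and $\rho\le1$. For each $n$, let $G$ map a linear space of smooth functions to itself. Suppose that $G(0)=O(\rho)$ and that, for all $X,X'=O(\rho)$ and all integers $k\ge0$,
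$$X-X'=O(h^k\rho)\ \Longrightarrow\ G(X)-G(X')=O(h^{k+1}\rho).$$
Then there is $X=G(0)+O(h\rho)$ with $X\approx G(X)$. Different components may carry different weights.

*Proof.* Put $X_0=0$ and $X_{k+1}=G(X_k)$. By induction, $X_{k+1}-X_k=O(h^k\rho)$. Choose $k(n)\to\infty$ so slowly that, for $2\le k\le k(n)$, all $\mathsf Z$-derivatives of $X_{k+1}-X_k$ of order at most $k$ are bounded by $h^{k-1}\rho$. Set $X=X_{k(n)}$. Summation gives $X-X_1=O(h\rho)$, and $G(X)-X=X_{k(n)+1}-X_{k(n)}$ is negligible. ∎

The map $G$ may lose derivatives, since $O(\rho)$ controls all of them.

## 3. The cascade

Let $N\le R$ be positive integer powers of $n$.

**Definition.** An approximate solution on $[-T,0]\times\mathbb T^3_R$, with $T\ge1/\delta$, *ends in a $(\delta,B)$-laminate on the set $E$* if
$$(u,p)(t,x)=(u^0,p^0)(t,x,x_2)\qquad\text{for }-1/\delta\le t\le0,$$
where the profile $(u^0,p^0)(t,x,y)$ is tempered, is $2\pi$-periodic in $y$, and has the following properties.

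* **(L1)** It solves the unforced equations (NS), with $\nabla$ replaced by $\nabla+e_2\partial_y$, up to negligible errors.
* **(L2)** With respect to $\mathsf Z=(\delta^{-1}\partial_t,N\nabla,\partial_y)$,
$$u^0=\big(V(x)+\sqrt2A(x)\sin y\big)e_1+b,$$
where $V=O(B)$, $A=O(1)$, $b=O(\delta)$ and $\partial_yp^0=O(\delta)$.
* **(L3)** $A=1$ within distance $cN$ of $E$, for some constant $c>0$.

The *density* of $E$ is $|E|/|\mathbb T_R^3|$.

**Proposition 4.** There is an absolute integer $M\ge100$ with the following property. Let $K$ be a positive integer power of $n$, and suppose that
$$\delta=K^{-M},\qquad a=K^{-20},\qquad B\ge1,\qquad B^2/N\le\delta,\qquad 0<\nu\le N^{-3}.$$
If $u$ ends in a $(\delta,B)$-laminate on $E$, there is an approximate solution $u^+$ on the same domain such that:

1. $u^+=u$ for $t\le-1/(2\delta)$, and $|u^+-u|+N^{-1}|\nabla(u^+-u)|\le C_\epsilon n^\epsilon$ for every $\epsilon>0$.
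2. After the change of variables
$$x'=N(x_1,x_3,x_2),\quad t'=Nat,\quad u'=a^{-1}(u_1^+,u_3^+,u_2^+),\quad \nu'=\nu N/a,\tag{1}$$
the field $u'$ ends in a $(K^{-1},B/a)$-laminate on a set $E'\subset\mathbb T^3_{NR}$. The density of $E'$ is at least a constant times that of $E$.

We prove this in Section 4.

### Proof of Theorem 1

It suffices to treat $d=3$, since we can add dummy variables and zero components.

**Parameters.** Fix an integer $m\ge4$ and put $Q=5m^2$. Define
$$\delta_j=n^{-M^{Q-j}}\quad(0\le j\le Q),\qquad K_j=\delta_{j+1}^{-1},\qquad N=\delta_0^{-3},\qquad B_j=\prod_{i<j}K_i^{20}.$$
Then $\delta_j=K_j^{-M}$ and $B_j\le K_0^{40}\le\delta_0^{-1}$, so $B_j^2/N\le\delta_j$. Define viscosities by $\nu^{(j+1)}=\nu^{(j)}NK_j^{20}$ and $\nu^{(Q)}=N^{-3}$. All of them are at most $N^{-3}$.

**The first laminate.** Take $R=N^m$. Let $A$ be a fixed bump function of $(x_2,x_3)/N$, equal to $1$ for $|x_2|,|x_3|\le2N$ and supported in $|x_2|,|x_3|\le3N$. Solve
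$$\partial_t\mathsf U=\nu^{(0)}(\nabla+e_2\partial_y)^2\mathsf U,\qquad \mathsf U|_{t=-1/\delta_0}=\sqrt2A\sin y.$$
The solution is a Gaussian average of translates of its datum. Hence $\mathsf U=O(1)$ and $\mathsf U-\sqrt2A\sin y=O(\nu^{(0)}/\delta_0)=O(\delta_0)$.

The profile $\mathsf Ue_1$, with zero pressure, satisfies (L1) exactly. It gives a $(\delta_0,1)$-laminate on $\{|x_2|,|x_3|\le N\}$, a set of density $cN^{2-2m}$.

**Iteration.** Apply Proposition 4 $Q$ times. Undo the changes of variables (1), and rescale $[-1/\delta_0,0]\times\mathbb T_R^3$ to $[0,1]\times\mathbb T^3$. In these physical variables, the units of length, velocity and time at level $j$ are $\lambda_j^{-1}$, $a_j$ and $(a_j\lambda_j)^{-1}$, where
$$\lambda_j=N^{m+j},\qquad N^{-m}\le a_j=N^{1/3-m}/B_j\le N^{1/3-m}.$$
The physical viscosity is $\nu=N^{-3}a_Q/\lambda_Q\le\lambda_Q^{-1}$. It is a fixed negative power of $n$.

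Let $u$ be the Leray projection $\mathbb P$ of the resulting approximate solution. This changes it negligibly. Then $u$ solves (NS) exactly with the negligible force $f=\mathbb P(\partial_tu+u\cdot\nabla u-\nu\Delta u)$. In particular, $\|f\|_{C^m}\le\nu^m$ for large $n$.

**Data.** The datum is that of the first laminate. For $s=2-2/m$, interpolation between $L^2$ and $H^2$ gives
$$\|u(0)\|_{H^s}\le Ca_0\lambda_0^sN^{1-m}=CN^{-2/3}.$$

**Regularity.** Let $0<1/r\le\sigma\le1-3/m$. The first laminate has $C^\sigma$ norm at most $Ca_0\lambda_0^\sigma\le CN^{-2}$.

The increment added at level $j$ has $C^\sigma$ norm at most $C_\epsilon n^\epsilon a_j\lambda_{j+1}^\sigma$. It is supported in a time interval of length at most $N^{1/3}/(a_j\lambda_j)$. Its $L^r_tC^\sigma_x$ norm is therefore at most
$$C_\epsilon n^\epsilon a_j^{1-1/r}N^{4/(3r)}\lambda_{j+1}^{\sigma-1/r}\le C_\epsilon n^\epsilon N^{-3+1/m+4/3}\,\nu^{1/r-\sigma}.$$
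Summing over $j$ gives $\|u\|_{L^r_tC_x^\sigma}\le N^{-1}\nu^{1/r-\sigma}$ for large $n$.

**Dissipation.** Work in the units of level $Q$, for $-1\le t\le0$. By (L2) and (L3), $\partial_{x_2}u_1=\sqrt2\cos x_2+o(1)$ on every grid cube of side $2\pi$ meeting the final set $E$. That set has density at least $c_mN^{2-2m}$. Dissipation per unit volume scales like velocity squared, so for large $n$
$$\mathcal E[u]\ge c_m\,a_Q^2N^{-3}N^{2-2m}\ge c_mN^{-4m-1}\ge N^{-5m}\ge\nu^{1/m}.$$
The energy identity also gives $\mathcal E[u]\le1$.

**Conclusion.** For each $m$ choose $n$ large enough for these bounds, and call the result $u_m,\nu_m$. This gives assertions 1–3.

Put $\tau_m=\log(1/\nu_m)$. We may arrange that $\tau_{m+1}\ge2\tau_m$. Let $g$ be the piecewise linear function with $g(\tau_m)=\log\mathcal E[u_m]$. Since $g(\tau_m)=o(\tau_m)$, the slopes of $g$ tend to zero. Hence $L(\nu)=\exp g(\log(1/\nu))$ is slowly varying, which proves assertion 4. ∎

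## 4. Proof of Proposition 4

Set
$$h=1/K,\qquad a=h^{20},\qquad \kappa=h^{30},\qquad\theta=\delta^{1/2},\qquad s=\kappa t.$$
We use profiles depending on $(s,x,y)$ with $y\in\mathbb T^3$. From now on $\partial_j=\partial/\partial y_j$, and $\nabla$ acts on $x$ only.

Write $\langle F\rangle_j$ for the mean in $y_j$, $\overline F$ for the mean in all of $y$, and $\widetilde F=F-\langle F\rangle_3$. The operator $\partial_j^{-1}$ is the mean-zero antiderivative.

There are two stages, corresponding to $\gamma=1$ and $\gamma=K$. In each we use
$$I_\gamma=\{-\Lambda/\gamma\le s\le0\},\qquad \mathsf Z=(\gamma^{-1}\partial_s,N\nabla,\partial_1,\partial_2,\partial_3),\qquad W_\gamma=e^{\gamma s/2}.$$
Both intervals lie in $t>-1/(2\delta)$, and the bounds (L2) remain valid for this $\mathsf Z$. A profile that is $O(n^CW_\gamma)$ is negligible on the left half of $I_\gamma$.

By (L3) we can choose cutoffs $\chi(x),\chi'(x)=O(1)$ such that $A=1$ on $\operatorname{supp}\chi$, $\chi=1$ on $\operatorname{supp}\chi'$, and $\chi'=1$ within distance $cN/10$ of $E$. Call a profile *admissible* if it is independent of $y_3$, and is also independent of $y_1$ when $x\notin\operatorname{supp}\chi$.

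Define
$$U=\sqrt2A\sin y_2,\qquad U'=\partial_2U,\qquad D_0=\partial_s+U\partial_1,\qquad \Phi=K^2\chi e^s\sin y_1.$$
Subscripts on $\Phi$ denote derivatives in $s$ and $y_1$. Since $\langle U^2\rangle_2=A^2$,
$$\langle D_0^2\Phi\rangle_2=\Phi_{ss}+A^2\Phi_{11}=0.\tag{2}$$

### 4.1 The profile equations

Profiles are evaluated by substituting successively $y_j=\psi_j$, where
$$\psi_1=\kappa x_1-sV(x),\qquad \psi_2=x_2-\Phi(s,x,y_1),\qquad \psi_3=N\big(x_3-\theta\zeta(s,x,y_1,y_2)\big).$$
The function $\zeta$ is an unknown. The result is periodic in $x$ because $\kappa R$ is an integer.

Physical derivatives correspond to the operators
$$\mathcal D=\nabla+\sum_jk_j\partial_j,\qquad \mathcal D_t=\kappa\partial_s+\sum_jk_j^0\partial_j,$$
where $k_j=\mathcal D\psi_j$ and $k_j^0=\mathcal D_t\psi_j$ are defined recursively. Thus
$$k_1=\kappa e_1-s\nabla V,\qquad k_2=e_2-\nabla\Phi-\Phi_1k_1,\qquad k_3=N(e_3-\theta\mathcal D\zeta).$$
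Since $k_j$ and $k_j^0$ do not depend on $y_j$,
$$\overline{\mathcal DF}=\nabla\overline F,\qquad\overline{\mathcal D_tF}=\partial_t\overline F.\tag{3}$$

In the rest of this section $u,p$ denote the profiles
$$u=u^0(t,x,y_2)+w,\qquad w=\Big(v_1,\ \kappa\big[v_2+\Phi_s+(U+v_1)\Phi_1\big],\ \kappa\theta v_3\Big),$$
$$p=p^0(t,x,y_2)+q_0+q_1+\kappa^2q_2+\kappa^2\theta N^{-1}q_3.$$
The unknowns are $v=(v_1,v_2,v_3)$ and $q=(q_1,q_2,q_3)$. Each $q_j$ with $j\ge1$ depends only on $s,x,y_1,\dots,y_j$ and satisfies $\langle q_j\rangle_j=0$. The slow pressure is defined by
$$q_0=-\Delta^{-1}\operatorname{div}\operatorname{div}\,\overline{u^0\otimes w+w\otimes u^0+w\otimes w}.\tag{4}$$

Put $\omega_j=k_j^0+u\cdot k_j$. Then
$$\mathcal D_t+u\cdot\mathcal D=\kappa\partial_s+u\cdot\nabla+\sum_j\omega_j\partial_j,\qquad \mathcal D\cdot u=\nabla\cdot u+\sum_j\partial_j\omega_j.\tag{5}$$
Direct substitution gives
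$$\omega_1=\kappa(U+v_1)+\beta_1,\qquad \beta_1=\kappa b_1-s\,u\cdot\nabla V,$$
$$\omega_2=\kappa v_2+\beta_2,\qquad \beta_2=b_2-u\cdot\nabla\Phi-\Phi_1\beta_1.$$

We introduce one more unknown $z$, with $\langle z\rangle_3=0$. We replace $\omega_3$ by $\kappa z$ in (5), and impose $\omega_3=\kappa z$ as a separate equation. The material derivative becomes $\kappa D+D'$, where
$$D=\partial_s+(U+v_1)\partial_1+v_2\partial_2+z\partial_3,\qquad D'=u\cdot\nabla+\beta_1\partial_1+\beta_2\partial_2.$$

Call an expression *tame* if it is a finite sum of multilinear terms in $\Phi,v,z,q,\zeta$, built from:

* products and averages in $y$;
* the operators $\partial_j$, $N\nabla$ and $\nabla^2\Delta^{-1}$;
* coefficients that are $O(1)$ and independent of $y_1,y_3$.

The tame expressions below come from fixed formulas, so their degrees are bounded by an absolute constant $C_0$. For example, $\beta_1/\delta$ and $\beta_2/\delta$ are tame, because $B^2/N\le\delta$ and $\Phi_s=\Phi$.

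Consider the momentum and divergence residuals. The terms containing none of $\Phi,v,z,q,\zeta$ add up to the residuals in (L1), and so are negligible. The other terms are, respectively,
$$\kappa D(Ue_1+w)+\kappa e_1\partial_1q_1+\kappa^2(\kappa e_1\partial_\Phi+e_2\partial_2)q_2+\kappa^2\theta e_3\partial_3q_3+\delta\cdot(\text{tame}),\tag{6}$$
$$\kappa(\partial_1v_1+\partial_2v_2+\partial_3z)+\delta\cdot(\text{tame}),$$
where $\partial_\Phi=\partial_1-\Phi_1\partial_2$. The last term of (6) collects the contributions of:

* $\kappa Db$ and $D'u$;
* $-\partial_2p^0\,\mathcal D\Phi$, $\nabla q_0$ and $-\kappa^2\theta^2\partial_3q_3\,\mathcal D\zeta$;
* the other terms in $q_1,q_2,q_3$, each of which carries a slow gradient or a factor $N^{-1}$;
* the viscous term, whose prefactor is at most $\nu N^2B\le\delta$.

Divide the three components of (6) by $\kappa$, $\kappa^2$ and $\kappa^2\theta$. Then subtract $\Phi_1$ times the first from the second, using
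$$D\big[\Phi_s+(U+v_1)\Phi_1\big]=\Phi_1D(U+v_1)+D_0^2\Phi+2(D_0\Phi_1)v_1+\Phi_{11}v_1^2.$$
We arrive at the system
$$Dv_1+U'v_2+\partial_1q_1+\kappa^2\partial_\Phi q_2=\mathcal R_1,\tag{E1}$$
$$Dv_2+D_0^2\Phi+2(D_0\Phi_1)v_1+\Phi_{11}v_1^2-\Phi_1\partial_1q_1+\partial_2q_2-\kappa^2\Phi_1\partial_\Phi q_2=\mathcal R_2,\tag{E2}$$
$$Dv_3+\partial_3q_3=\mathcal R_3,\tag{E3}$$
$$\partial_1v_1+\partial_2v_2+\partial_3z=\mathcal R_4-\overline{\mathcal R_4},\tag{E4}$$
$$D\zeta-v_3=\mathcal R_5:=\frac{b_3}{\kappa\theta}-\frac{D'\zeta}{\kappa}-\frac z{N\theta}.\tag{E5}$$
Equation (E5) is $\omega_3=\kappa z$. Equation (E4) imposes only the mean-free part of incompressibility; Lemma 5 recovers the rest.

Each $\mathcal R_j$ is $\theta\kappa^{-2}$ times a tame expression. **Fix $M$ so that $M/2-60-2C_0\ge100$.** Then the remainders have two properties.

* **(R1)** If all arguments are $O(K^2)$, every term of $\mathcal R_j$ is $O(h^{100})$. An additional factor $h^k$ or $W_\gamma$ in the bound for one argument carries over to the term.
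* **(R2)** Every term of $\mathcal R_1,\dots,\mathcal R_4$ contains one of $\Phi,v,z,q$. If it contains $\zeta$, it also contains a $y_3$-derivative of $v$ or $q_3$, because $\zeta$ enters only through $k_3\partial_3$.

**Lemma 5.** Suppose that the unknowns are $O(K^2)$ and solve (E1)–(E5) on $I_\gamma$ up to negligible errors. Suppose also that $g=\nabla\cdot\overline w$ is negligible near the left endpoint. Then
$$\mathcal D_tu+u\cdot\mathcal Du+\mathcal Dp-\nu\mathcal D^2u\approx0,\qquad\mathcal D\cdot u\approx0.\tag{7}$$
If nothing depends on $y_3$, equation (E5) is not needed.

*Proof.* The first assertion follows from the derivation above. By (E4), $\mathcal D\cdot u$ is independent of $y$ up to a negligible error. By (3) and (L1), therefore, $\mathcal D\cdot u\approx g$. Averaging the momentum equation gives
$$\partial_t\overline u+\operatorname{div}\overline{u\otimes u}-\overline u\,g+\nabla\overline p-\nu\Delta\overline u\approx0.$$
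Subtract the averaged equation for $u^0$, take the divergence, and use (4). We obtain
$$\partial_sg\approx\kappa^{-1}\big(\nabla\cdot(\overline u\,g)+\nu\Delta g\big).$$
Now $g=O(1)$ and $\kappa^{-1}(B/N+\nu)\le h$. Integrating from the left endpoint shows that $g=O(h^k)$ implies $g=O(h^{k+1})$. Hence $g$ is negligible. ∎

### 4.2 The linear problem

For an admissible $X=(v_1,v_2,v_3,q_1,q_2)$, put
$$\mathcal LX=\begin{pmatrix}D_0v_1+U'v_2+\partial_1q_1\\ D_0v_2+2(D_0\Phi_1)v_1-\Phi_1\partial_1q_1+\partial_2q_2\\ D_0v_3\\ \partial_1v_1+\partial_2v_2\end{pmatrix}.$$

We use the following elementary fact.

**(ODE)** For real $c$, the operator $\partial_s-c$ on $I_\gamma$ has a right inverse of norm at most $\Lambda/\gamma$ for the norm $\sup|F|/W_\gamma$.

To see this, integrate from the left endpoint if $c\le\gamma/2$, and from $s=0$ otherwise. In both cases the weighted kernel $e^{(c-\gamma/2)(s-s')}$ is at most $1$.

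**Lemma 6.** Let $\gamma\in\{1,K\}$. There is a linear operator $S$, defined on admissible $F=(F_1,\dots,F_4)$ with $\overline{F_4}=0$, such that $SF$ is admissible and, for any sequence of numbers $\rho\le1$,
$$F=O(\rho W_\gamma)\quad\Longrightarrow\quad SF=O(K^{10}\rho W_\gamma),\qquad\mathcal LSF\approx F.$$

*Proof.* Multiply $F$ by a fixed cutoff function of $\gamma s+\Lambda$ that vanishes near $0$ and equals $1$ on $[1,\infty)$. This changes $F$ negligibly. We solve the resulting problem exactly. Below, all sizes are relative to $\rho W_\gamma$.

The forward inverse of $D_0$ is
$$JF(s,x,y)=\int_{-\Lambda/\gamma}^sF\big(s',x,y_1-(s-s')U,y_2\big)\,ds'.$$
It preserves admissibility and sizes. Indeed, derivatives in $x$ and $y$ produce only powers of $|s-s'|\le\Lambda$, and $\partial_sJF=F-U\partial_1JF$. Set $v_3=JF_3$.

*First and fourth equations.* Seek
$$v_1=D_0\xi-U'\eta,\qquad v_2=D_0\eta,$$
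and write $P=\partial_1q_1$. The two equations become
$$D_0^2\xi+P=F_1,\qquad D_0(\partial_1\xi+\partial_2\eta)=F_4.$$
They are solved by
$$\xi=J^2(F_1-P),\qquad\eta=\partial_2^{-1}(JF_4-\partial_1\xi)+\eta_0(s,x,y_1),$$
with $\eta_0$ arbitrary, provided that
$$\langle J^2P\rangle_2=H:=\partial_1^{-1}\langle\partial_1J^2F_1-JF_4\rangle_2.\tag{8}$$
The last average has zero mean in $y_1$ because $\overline{F_4}=0$. By admissibility it vanishes outside $\operatorname{supp}\chi$. So we may take $A=1$ when solving (8).

On functions independent of $y_2$, the operators $\langle J\,\cdot\rangle_2$ and $\langle J^2\,\cdot\rangle_2$ are causal convolutions in $s$. On the mode $e^{ily_1}$, the Laplace symbol of the first is
$$\frac1{2\pi}\int_0^{2\pi}\frac{dy_2}{\lambda+i\sqrt2\,l\sin y_2}=(\lambda^2+2l^2)^{-1/2}.$$
Differentiating in $\lambda$ shows that the symbol of the second is $\lambda(\lambda^2+2l^2)^{-3/2}$. Their product is $\lambda(\lambda^2+2l^2)^{-2}$. Since $H$ vanishes near the left endpoint, (8) is solved by
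$$P=(\partial_s^2-2\partial_1^2)^2\int_{-\Lambda/\gamma}^s\langle JH\rangle_2\,ds'.$$
This has zero mean in $y_1$, and we set $q_1=\partial_1^{-1}P$.

Each $\partial_s$ costs at most $K$, so $P$ has size $K^4$. The velocities $v_1^\circ,v_2^\circ$ obtained with $\eta_0=0$ have size $K^5$.

*Second equation.* We have $\langle U'D_0\Phi_1\rangle_2=0$, because $\langle U'\rangle_2=\langle UU'\rangle_2=0$. The $y_2$-mean of the second equation is therefore
$$(\partial_s^2+A^2\partial_1^2)\eta_0=\big\langle F_2-D_0v_2^\circ-2(D_0\Phi_1)v_1^\circ\big\rangle_2+\Phi_1P.$$
The right side is admissible and has size $K^7$. Its nonzero modes in $y_1$ are supported where $A=1$.

On each mode we thus need to invert $(\partial_s-|l|)(\partial_s+|l|)$, which we do by (ODE). Time derivatives are estimated from the equation. They cost powers of $|l|$, which the rapid decay of the Fourier coefficients absorbs. So $\eta_0$ is admissible and has size $K^7$.

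It follows that $v_1$ has size $K^7$ and $v_2$ has size $K^8$. The rest of the second equation has zero mean in $y_2$. Applying $\partial_2^{-1}$ determines $q_2$, of size $K^9$. ∎

In the next two subsections we bound multilinear terms factor by factor. Each bound therefore comes with the difference bound required by Lemma 3: changing the unknowns by $h^k$ times their allowed size changes the term by $h^k$ times the stated bound.

### 4.3 First stage: bending the layers

Take $\gamma=1$ and $z=q_3=\zeta=0$, and omit (E5). By (2) we may define
$$q_*=-\partial_2^{-1}D_0^2\Phi=O(K^2W_1).$$
We seek an admissible $X=(v,q_1,q_2-q_*)=O(aW_1)$. Equations (E1)–(E4) read $\mathcal LX=\mathcal G(X)$, where $\mathcal G$ consists of:

* the quadratic terms $v_1\partial_1v_j+v_2\partial_2v_j$ and $\Phi_{11}v_1^2$, which are $O(K^2a^2W_1)$;
* the two terms containing $\kappa^2\partial_\Phi q_2$, which are $O(\kappa^2K^6W_1)$;
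* the remainders, which are $O(h^{100}W_1)$ by (R1) and (R2).

Thus $\mathcal G(X)=O(h^{18}aW_1)$. It is admissible, and its fourth component has zero mean. By Lemma 6, $S\mathcal G(X)=O(h^8aW_1)$, so Lemma 3 applies to $S\mathcal G$.

We obtain profiles $v^{\rm I},q_1^{\rm I},q_2^{\rm I}$ solving (E1)–(E4) up to negligible errors, with $v^{\rm I}=O(aW_1)$. By Lemma 5 they satisfy (7).

On the left half of $I_1$, the function $\Phi$ and all corrections are negligible. There the evaluated velocity and pressure differ negligibly from the given ones. We join the two with a time cutoff in that half. This gives an approximate solution on $[-T,0]$ that equals the evaluated profile for $s\ge-\Lambda/2$, and in particular on $I_K$.

### 4.4 Second stage: growing the streaks

Take $\gamma=K$. The unknowns are $\zeta$ and
$$X=\big(\langle v\rangle_3-v^{\rm I},\ q_1-q_1^{\rm I},\ q_2-q_2^{\rm I}\big),\qquad Y=(\tilde v_1,\ h\tilde v_2),\qquad Z=(\tilde v_3,\ h^2z,\ h^2q_3).$$
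Their allowed sizes are
$$X,Y,Z=O(aW_K),\qquad\zeta=O(a).$$
We require $X$ and $\zeta$ to be admissible. We require $Y$ and $Z$ to have zero mean in $y_3$ and to be supported in
$$\Sigma=\{x\in\operatorname{supp}\chi',\ |y_1|\le\tfrac14,\ |y_2|\le\tfrac14\}.$$
The operations below preserve these conditions. In particular, the terms $\nabla q_0$ and $\overline{\mathcal R_4}$ are independent of $y$, so they do not enter the oscillating equations.

Subtract from (E1)–(E4) the same equations for the first-stage solution. By (R2), each remaining term of $\mathcal R_1,\dots,\mathcal R_4$ contains a component of $X$, $Y$ or $Z$. The same holds for $\widetilde{\mathcal R}_5$. All these terms are therefore $O(h^{100}W_K)$.

The remaining quadratic terms are $O(K^3a^2W_K)=O(h^{17}aW_K)$. The largest is $z\partial_3v_2$. We now put the system in fixed-point form.

*The equation for $X$.* The $y_3$-means of (E1)–(E4) read $\mathcal LX=\mathcal G_1$, where $\mathcal G_1=O(h^{17}aW_K)$ is admissible and has mean-zero fourth component. We impose
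$$X=S\mathcal G_1.\tag{9}$$
The right side is $O(h^7aW_K)$.

*The equation for $Y$.* On $\Sigma$ we have $A=\chi=1$. Hence $U'=m_1$ and $2D_0\Phi_1=K^2e^sm_2$, where
$$m_1=\sqrt2\cos y_2\ge1,\qquad m_2=2(\cos y_1-\sqrt2\sin y_1\sin y_2)\ge1.$$
Multiply the oscillating parts of (E1) and (E2) by $h$ and $h^2$ respectively. They become
$$h\partial_sY+\begin{pmatrix}0&m_1\\m_2&0\end{pmatrix}Y=\mathcal G_2.\tag{10}$$
Here $\mathcal G_2$ consists of $-hU\partial_1Y$, the term $(0,(1-e^s)m_2Y_1)$, quadratic terms and remainders. Since $1-e^s=O(h)$ on $I_K$, we have $\mathcal G_2=O(haW_K)$.

The matrix in (10) is smoothly diagonalizable near $\Sigma$, with eigenvalues $\pm\mu$, where $\mu=\sqrt{m_1m_2}\ge1$. By (ODE), the left side of (10) has a right inverse $S'$ that preserves the support condition and each class $O(\rho W_K)$. Derivatives of $\mu$ in the kernels produce only powers of $K|s-s'|\le\Lambda$.

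Fix a bump function $\phi(y_1,y_2)$ supported in $|y_1|,|y_2|<\frac14$ and equal to $1$ for $|y_1|,|y_2|\le\frac15$. Then
$$Y_*=\sqrt2\,a\,\chi'\phi\,e^{K\mu s}\sin y_3\;(1,\,-\mu/m_1)$$
solves the homogeneous version of (10), and $Y_*=O(aW_K)$. We impose
$$Y=Y_*+S'\mathcal G_2.\tag{11}$$

*The equations for $Z$.* The oscillating parts of (E5), (E4) and (E3) are
$$\begin{aligned}\tilde v_3&=\tilde v_1\partial_1\zeta+\tilde v_2\partial_2\zeta-\widetilde{\mathcal R}_5,\\ h^2z&=h^2\partial_3^{-1}\big(\widetilde{\mathcal R}_4-\partial_1\tilde v_1-\partial_2\tilde v_2\big),\\ h^2q_3&=h^2\partial_3^{-1}\big(\widetilde{\mathcal R}_3-\widetilde{Dv_3}\big).\end{aligned}\tag{12}$$
Since $\tilde v_2$ and $\partial_s\tilde v_3$ are $O(KaW_K)$, all three right sides are $O(haW_K)$.

*The equation for $\zeta$.* We solve the $y_3$-mean of (E5) with $\zeta=0$ at $s=0$:
$$\zeta=\int_0^s\big\langle v_3+\mathcal R_5-(U+v_1)\partial_1\zeta-v_2\partial_2\zeta\big\rangle_3\,ds'.\tag{13}$$
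The integrand is $O(a)$ and $|s|\le\Lambda h$. So the right side is $O(ha)$.

Apart from the fixed term $Y_*$, every right side in (9) and (11)–(13) gains a factor $h$ over the allowed size. Lemma 3 gives a solution of (E1)–(E5) up to negligible errors, with
$$\tilde v_1=\sqrt2\,a\,\chi'\phi\,e^{K\mu s}\sin y_3+O(ha),\qquad \zeta|_{s=0}=0.\tag{14}$$
The second identity holds because it holds for every iterate.

On the left half of $I_K$ the increments $X,Y,Z$ are negligible. Hence $\nabla\cdot\overline w$ is negligible there, and Lemma 5 gives (7). The first-stage profiles do not depend on $y_3$, so introducing $\zeta$ does not alter their evaluation. We can therefore join the new solution to the first-stage solution by a time cutoff in the left half of $I_K$.

Call the result $u^+$. Assertion 1 of Proposition 4 follows because $u^0-Ve_1$ and $w$ are $O(1)$, and every $k_j$ is $O(N)$.

### 4.5 The new laminate

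Under (1), the window $-K\le t'\le0$ becomes
$$-\tau\le t\le0,\qquad \tau=\frac K{Na}=\frac{K^{21}}N.$$
It lies in the right half of $I_K$. In the old variables, the derivatives required by the new condition (L2) are $(\tau\partial_t,\nabla,\partial_y)$, where $y$ is the new scalar phase.

For a profile $F$, define $\widehat F(t,x,y)$ by substituting
$$y_1=\psi_1,\qquad y_2=\psi_2,\qquad y_3=y-N\theta\zeta.$$
Setting $y=Nx_3=x_2'$ recovers the evaluation of $F$. The new profile is $(\widehat u,\widehat p)$, rescaled by (1).

**Property (L1).** By the chain rule,
$$(\nabla+Ne_3\partial_y)\widehat F=\widehat{\mathcal DF},\qquad\partial_t\widehat F=\widehat{\mathcal D_tF}.$$
So (L1) follows from (7).

**Property (L2).** Regard $\psi_1,\psi_2$ as functions of $(t,x)$. With respect to the new derivatives, their explicit formulas give
$$\nabla\psi_1,\ \nabla\psi_2=O(1),\qquad \tau\partial_t\psi_1,\ \tau\partial_t\psi_2,\ \tau\partial_t(Ks)=O(\tau B),$$
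and $\tau B\le1$. By (14), $\zeta=s\int_0^1(\partial_s\zeta)(\lambda s)\,d\lambda$. Since $\partial_s\zeta=O(Ka)$ and $s=O(\kappa\tau)$, the phase shift satisfies
$$N\theta\widehat\zeta=O(N\theta\kappa\tau Ka)=O(\theta\kappa K^2)=O(h).$$

The chain rule now has two consequences. First, $F=O(\rho)$ in the second stage implies $\widehat F=O(\rho)$, for a constant weight $\rho$. Second, if $F$ is also independent of $y_3$, then $\widehat F-\widehat F|_{t=0}=O(\tau B\rho)$.

Define
$$V'=a^{-1}\widehat{\langle u_1\rangle_3}\,\big|_{t=0}=O(B/a),\qquad A'=\chi'\,\phi(\psi_1,\psi_2)\big|_{t=0}=O(1).$$
Since $\tau B^2/a\le K^{41}\delta\le h$, formula (14) gives
$$a^{-1}\widehat u_1=V'+\sqrt2A'\sin y+O(h).$$
The other two components satisfy $a^{-1}\widehat u_2,\ a^{-1}\widehat u_3=O(\kappa K^2/a)=O(h^8)$. Finally,
$$a^{-2}\partial_y\widehat p=a^{-2}\kappa^2\theta N^{-1}\widehat{\partial_3q_3}=O(h).$$
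This is (L2) with parameters $(h,B/a)$.

**Property (L3).** At $t=0$,
$$\psi_1=\kappa x_1,\qquad\psi_2=x_2-K^2\chi\sin(\kappa x_1).$$
Thus $|\nabla\psi_1|,|\nabla\psi_2|\le2$ and $\partial_{x_2}\psi_2=1+o(1)$.

Tile $\mathbb T^3_R$ by cubes of side $2\pi/\kappa$, which is much smaller than $N$. In each cube meeting $E$, keep the points where $|\psi_1|,|\psi_2|\le\frac1{20}$ modulo $2\pi$. Integrating first in $x_2$ shows that they fill at least a fixed fraction of the cube.

Within distance $\frac1{20}$ of these points we have $\chi'=1$ and $\phi(\psi_1,\psi_2)=1$, so $A'=1$. Their image $E'$ under (1) therefore satisfies (L3) and the density bound. This proves Proposition 4. ∎

## 5. Proof of Theorem 2

### Upper bounds

Let $u_\ell$ be the mollification of $u$ at scale $\ell$ by a standard mollifier $G$. Put
$$\tau_\ell(u,f)=(u\otimes f)_\ell-u_\ell\otimes f_\ell,\qquad e(t)=\tfrac12\int\operatorname{tr}\tau_\ell(u,u)\,dx.$$
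Let $\mathcal E(t)$ be the total dissipation up to time $t$. Lemma 2 of [DE], which is the difference of the energy balances for $u$ and $u_\ell$, states that for a.e. $t$
$$\mathcal E(t)+e(t)=e(0)+\int_0^t\!\!\int\Big(-\nabla u_\ell:\tau_\ell(u,u)+\nu|\nabla u_\ell|^2+\operatorname{tr}\tau_\ell(u,f)\Big).$$

Let $\mathcal Y=\operatorname{ess\,sup}_t(\mathcal E(t)+e(t))$, which is finite. We have $e(0)\le C\ell^{2\sigma}$. The bilinear form $\int\operatorname{tr}\tau_\ell$ is nonnegative, so Cauchy–Schwarz bounds the force term by $C\ell^\sigma\mathcal Y^{1/2}$. Hence
$$\mathcal Y\le C\ell^{2\sigma}+2\int_0^1\!\!\int|\nabla u_\ell|\,|\tau_\ell(u,u)|+2\nu\int_0^1\|\nabla u_\ell\|_2^2\,dt.\tag{15}$$

**(a)** Take $\ell=\nu^{1/(1+\sigma)}$. Every vector of length at most $\ell$ is a difference of two vectors with lengths in $[\ell,3\ell]$. So all increments over distances at most $\ell$ have $L^3_{t,x}$ norm at most $C\ell^\sigma$.

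As in [CET], it follows that $\|\nabla u_\ell\|_{L^3_{t,x}}\le C\ell^{\sigma-1}$ and $\|\tau_\ell(u,u)\|_{L^{3/2}_{t,x}}\le C\ell^{2\sigma}$. Then (15) gives
$$\mathcal Y\le C\big(\ell^{2\sigma}+\ell^{3\sigma-1}+\nu\ell^{2\sigma-2}\big)\le C\nu^\alpha.$$

**(b)** The Fourier transform of the mollifier satisfies $1-|\widehat G(\xi)|^2\simeq\min(1,|\xi|^2)$. Plancherel's theorem gives
$$c\,\ell^2\|\nabla u_\ell\|_2^2\le e\le C\ell^2\|\nabla u\|_2^2.$$
Thus $\|e\|_{L^1_t}\le C\ell^2\mathcal Y/\nu$, while $\|e\|_{L^\infty_t}\le\mathcal Y$.

The matrix $\tau_\ell(u,u)$ is nonnegative, so its $L^1_x$ norm is at most $Ce$. Also $\|\nabla u_\ell\|_{L^r_tL_x^\infty}\le C\ell^{\sigma-1}$. By Hölder's inequality in time, the flux term in (15) is at most
$$C\ell^{\sigma-1}(\ell^2/\nu)^{1-1/r}\,\mathcal Y.$$
This is at most $\mathcal Y/2$ if $\ell=c\,\nu^{(r-1)/(r\sigma+r-2)}$ with $c$ small.

Since $r\le2$, the viscous term is at most
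$$C\nu\,\|\nabla u_\ell\|^r_{L^r_tL^\infty_x}\,(\mathcal Y/\ell^2)^{1-r/2}\le C\nu\ell^{r\sigma-2}\mathcal Y^{1-r/2}.$$
Therefore $\mathcal Y\le C\ell^{2\sigma}+C(\nu\ell^{r\sigma-2})^{2/r}\le C\nu^\alpha$. The last step uses $\sigma(r-1)\ge r\sigma-1$.

### Sharpness

Let $(u,f,\nu)$ run through the sequence of Theorem 1, and put
$$\lambda=\big\lceil\nu^{-\alpha/(2-2\alpha)}\big\rceil,\qquad u^\flat(t,x)=\lambda^{-1}u(t,\lambda x),\qquad f^\flat(t,x)=\lambda^{-1}f(t,\lambda x).$$
These solve (NS) with viscosity $\nu_\flat=\nu/\lambda^2$. We have $\nu_\flat\simeq\nu^{1/(1-\alpha)}$ and $\lambda^{-2}\simeq\nu_\flat^\alpha$.

The data remain bounded in $H^1$, and the forces still vanish to infinite order. Moreover,
$$\mathcal E[u^\flat]=\lambda^{-2}\mathcal E[u]=\nu_\flat^{\alpha+o(1)}.$$
Along a subsequence, the interpolation at the end of Section 3 writes this as $\nu_\flat^\alpha L(\nu_\flat)$ with $L$ slowly varying.

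In case (a), the bound in $L^3_tC_x^{1/3}$ gives, for $|z|\ge\nu_\flat^{1/(1+\sigma)}$,
$$\int_0^1\|u^\flat(t,\cdot+z)-u^\flat(t)\|_3^3\,dt\le C\lambda^{-2}|z|\le C\nu_\flat^\alpha|z|\le C|z|^{3\sigma}.$$

In case (b), $\frac{\alpha}{2-2\alpha}=\frac{\sigma-1/r}{1-\sigma}$. Assertion 3 of Theorem 1 then gives
$$\|u^\flat\|_{L^r_tC^\sigma_x}\le C\lambda^{\sigma-1}\nu^{1/r-\sigma}\le C.$$
This completes the proof. ∎
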